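\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{question}[theorem]{Question}
\newtheorem*{maintheorem}{Main Theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ftwo}{\mathbb F_2}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\wt}{\widetilde}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

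\title[Undecidability of concordance of surfaces]
{Concordance of surfaces is undecidable in every non-simply-connected
closed four-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that concordance of connected orientable surfaces in a closed
smooth four-manifold \(X\) is algorithmically decidable if and only if
\(X\) is simply connected. There is a universal constant \(k_0\) such
that, whenever \(\pi_1X\ne1\), the problem is undecidable for
null-homotopic surfaces of each genus \(k\ge k_0\). After \(k_0\)
stabilizations by \(S^2\times S^2\), it is undecidable for null-homotopic
two-spheres. It is then also undecidable within the homotopy class of a
\(\pi_1\)-injective surface, for example a fiber of an aspherical surface
bundle or a totally geodesic surface in a hyperbolic four-manifold. The
same conclusions hold for every equivalence relation between smooth
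isotopy and stable topological concordance, with or without local
flatness. The obstruction counts homomorphisms to finite \(2\)-groups from
the group of two lifts of the surface to the universal cover. The surfaces
are obtained by attaching tubes which encode a Turing machine in two
meridians, in a way that survives translation by the deck group.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

The known classification theorems for surfaces in four-manifolds up to
concordance have remarkably simple statements. Kervaire proved that every
two-knot in \(S^4\) is slice \cite{Kervaire}. Sunukjian showed that
connected orientable surfaces in a simply connected four-manifold are
classified by genus and homology class \cite{Sunukjian}, and Hellsten
completed the simply connected theory by treating nonorientable surfaces
\cite{Hellsten}. For general fundamental groups, Freedman--Quinn and Stong
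classified homotopic spheres with dual spheres by mod-two invariants
\cite{FQ,Stong}. Klug--Miller studied surfaces of positive genus under
related hypotheses \cite{KlugMiller}.

Niu recently carried the Freedman--Quinn obstruction over to
\(\pi_1\)-injective surfaces, and used it to find homotopic nonconcordant
surfaces in certain closed aspherical mapping tori \cite{Niu}. His
obstruction requires an element outside the surface subgroup whose square
lies inside it. His paper ends by asking what happens without such
elements, how to treat unparametrized surfaces in general, and under which
hypotheses one can hope for a classification. Behind these questions lies
a more basic one.

\begin{question}\label{q:main}
In which four-manifolds can homotopic surfaces be classified up to
concordance?
\end{question}

One might expect the difficulty to grow with \(\pi_1X\), so that
\(S^1\times S^3\), \(\mathbb{RP}^4\), the four-torus and the Enriques
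surface would be the next accessible cases. We show that an effective
classification of all surfaces exists in the simply connected case and in
no other.

Throughout, \(X\) is a closed connected smooth four-manifold, not
necessarily orientable. A \emph{surface} is a smooth embedding of a closed
\emph{connected} orientable surface \(\Sigma_g\), \(g\ge0\). Isotopy and
concordance refer to embedded images, so our concordance is the image
concordance of \cite{Niu}. Two surfaces \(F_0,F_1\) are
\emph{\(I\)-equivalent} if there is a continuous injection
\(C:\Sigma_g\times I\to X\times I\) with
\[
   C^{-1}(X\times\{i\})=\Sigma_g\times\{i\},
   \qquad
   C(\Sigma_g\times\{i\})=F_i\times\{i\},
   \qquad i=0,1 .
\]
No local flatness is required. They are \emph{stably \(I\)-equivalent} if
they are \(I\)-equivalent in \(X\#Z\) for some closed simply connected
smooth \(Z\), with the sum taken away from both surfaces. Thus
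\[
   \text{smoothly isotopic}
   \ \Longrightarrow\
   \text{concordant}
   \ \Longrightarrow\
   \text{stably \(I\)-equivalent}.
\]

Fix a Turing machine whose set \(A\subset\mathbb N\) of accepted inputs
and set \(B\subset\mathbb N\) of rejected inputs are \emph{recursively
inseparable}: no decidable set contains \(A\) and misses \(B\)
\cite[\S7.7]{Rogers}. An \emph{inseparable family} is a computable
sequence of pairwise homotopic surfaces \(F_*,F_0,F_1,\ldots\) in one
four-manifold such that
\begin{align*}
   n\in A&\ \Longrightarrow\ F_n\text{ is smoothly isotopic to }F_*,\\
   n\in B&\ \Longrightarrow\ F_n\text{ is not stably \(I\)-equivalent to }F_* .
\end{align*}
For such a family, no algorithm decides whether \(F_n\) is concordant to
the fixed surface \(F_*\). The same is true of every relation between
smooth isotopy and stable \(I\)-equivalence.

\begin{maintheorem}
There is an integer \(k_0\) such that the following hold for every
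\(k\ge k_0\) and every closed connected smooth four-manifold \(X\) with
\(\pi_1X\ne1\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item The manifold \(X\) contains an inseparable family of null-homotopic
surfaces of genus \(k\).
\item The manifold \(X\#k(S^2\times S^2)\) contains an inseparable family
of null-homotopic two-spheres.
\item Suppose that \(X\) is aspherical, and let \(F\subset X\) be a
\(\pi_1\)-injective surface of positive genus with subgroup
\(H\le\pi_1X\). Assume that \(H\cap sHs^{-1}=1\) for some
\(s\in\pi_1X\), or that \(F\) is a fiber of a bundle over an orientable
surface of positive genus. Then \(X\#k(S^2\times S^2)\) contains an
inseparable family of \(\pi_1\)-injective surfaces homotopic to \(F\).
\end{enumerate}
Moreover, for a closed connected smooth four-manifold \(X\), the following
are equivalent:
\begin{enumerate}[label=\textup{(\alph*)}]
\item \(X\) is simply connected;
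\item homotopic surfaces in \(X\) are concordant;
\item each homotopy class of surfaces in \(X\) contains finitely many
concordance classes;
\item some algorithm decides whether two homotopic surfaces in \(X\) are
concordant.
\end{enumerate}
\end{maintheorem}

The undecidability is not inherited from the ambient group, which may be
\(\Z/2\). Part (ii) shows that it is not caused by the topology of the
surface either. In particular, the dual sphere cannot be removed from the
Freedman--Quinn--Stong classification by adding finitely many further
computable invariants. Part (iii) applies to the base surfaces in Niu's
mapping tori, and to every totally geodesic surface in a closed hyperbolic
four-manifold; see Proposition~\ref{prop:examples}. If one asks only for
infinitely many concordance classes, then one stabilization suffices and
the hypothesis on \(H\) can be dropped; see
Corollary~\ref{cor:infinite}. Our examples have no dual spheres, and we do
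not address classification in the presence of a dual.

The closest earlier work is a recent preprint of Miller--Stees, who
construct infinitely many nonconcordant two-component links of spheres in
\(S^2\times S^2\) whose corresponding components are concordant
\cite{MillerStees}. Our surfaces are connected, and links enter only
through the universal cover. The use of nilpotent quotients in link
concordance goes back to Milnor and Stallings \cite{Milnor,Stallings}. It
has been developed for surface-links by Audoux--Meilhan--Yasuhara
\cite{AMY}, and for knots in non-simply-connected three-manifolds by Stees
and his predecessors; see \cite{Stees}. Nabutovsky--Weinberger proved that
\emph{isotopy} of high-dimensional knots is undecidable \cite{NW}. Such
arguments use the knot group, which is not a concordance invariant.

Our obstruction is defined as follows. The components of the preimage of
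\(F\) in the universal cover \(\wt X\) are indexed by \(\pi_1X/H\). For two
components \(p\ne q\) and a finite nilpotent group \(Q\), we count the
homomorphisms
\[
   \pi_1\bigl(\wt X\setminus(p\cup q)\bigr)\longrightarrow Q .
\]
The least of these counts, \(h_Q(F)\), is an invariant of stable
\(I\)-equivalence. It needs no marking of \(F\), no condition on the
normalizer of \(H\), and no self-dual double coset.

The geometric input is that a tube imposes one relation \([\mu,\lambda]=1\)
on the group of the complement, where \(\mu\) is a meridian, and that the
tube is standard when \(\lambda\) is already trivial. We need one reason
for \(\lambda\) to be trivial in the group itself, and another for the new
relation to be visible in a finite \(2\)-group. These two alternatives will
correspond to acceptance and rejection by the Turing machine. Decision
problems of this kind for finite quotients originate in work of Slobodskoi
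and Kharlampovich \cite{Slobodskoi,Kharlampovich}.

Two constraints arise from allowing an arbitrary nontrivial \(\pi_1X\).
There may be only two lifts of \(F\), so the whole machine has to be
written in two meridians \(x,y\). Also, every relation comes with all its
deck translates, and a deck transformation may exchange \(x\) and \(y\).
We meet both constraints by means of words \(u_i(x,y)\) which can take
arbitrary prescribed values in a finite \(2\)-group while all the
\(u_i(y,x)\) vanish.

\medskip
\noindent\textbf{Organization.}
Section~\ref{sec:obstruction} defines \(h_Q\) and proves its invariance.
Section~\ref{sec:tubes} describes the two tubing operations and computes
their effect on \(h_Q\). Section~\ref{sec:algebra} encodes the Turing
machine. Section~\ref{sec:applications} gives a general criterion and
deduces the Main Theorem. Section~\ref{sec:questions} lists some remaining
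problems.

\section{The two-lift obstruction}\label{sec:obstruction}

\subsection{Lifts, meridians, and the count}

\begin{convention}\label{conv:basic}
Let \(F\subset X\) be a surface and let \(z_0\in F\). Choose a basepoint on
a small normal circle at \(z_0\). Write
\[
   \pi=\pi_1X,\qquad
   G=\pi_1(X\setminus F),\qquad
   N=\ker(G\to\pi).
\]
Let \(\mu\in G\) be the class of the normal circle, and let \(H\le\pi\) be
the image of \(\pi_1(F,z_0)\). The image of \(g\in G\) in \(\pi\) is
denoted \(\bar g\). Commutators are \([u,v]=uvu^{-1}v^{-1}\).
\end{convention}

Let \(\wt F\) be the preimage of \(F\) in the universal cover \(\wt X\).
The map \(G\to\pi\) is onto, \(N=\pi_1(\wt X\setminus\wt F)\), and we
identify the components of \(\wt F\) with the cosets in \(\pi/H\). For
\(g\in G\), the element \(g\mu g^{-1}\in N\) is freely homotopic to a
normal circle of the component \(\bar gH\). We call it a \emph{meridian} of
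that component. Two meridians of one component are conjugate in \(N\), up
to inversion.

For distinct components \(p,q\), put
\[
   \Gamma_{pq}(F)=\pi_1\bigl(\wt X\setminus(p\cup q)\bigr).
\]
By transversality,
\begin{equation}\label{eq:Gamma}
   \Gamma_{pq}(F)
   =N/\ncl{\text{meridians of components other than }p,q}.
\end{equation}

\begin{lemma}\label{lem:evaluation}
Let \(x\) and \(y\) be meridians of \(p\) and \(q\), and let \(Q\) be a
nilpotent group. Then evaluation at \((x,y)\) is an injection
\(\Hom(\Gamma_{pq}(F),Q)\to Q\times Q\).
\end{lemma}

\begin{proof}
Since \(\wt X\) is simply connected, \(x\) and \(y\) normally generate
\(\Gamma_{pq}(F)\). They therefore generate its abelianization, and hence
each of its nilpotent quotients. If \(\phi\) and \(\psi\) agree on \(x\)
and \(y\), then the image of \((\phi,\psi)\) in the nilpotent group
\(Q\times Q\) is generated by two diagonal elements. So \(\phi=\psi\).
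\end{proof}

\begin{definition}\label{def:hQ}
Suppose that \(H\ne\pi\). For a finite nilpotent group \(Q\), set
\[
   h_Q(F)=\min_{p\ne q}\ \bigl|\Hom(\Gamma_{pq}(F),Q)\bigr|\ \le\ |Q|^2 .
\]
We call \(F\) \emph{unlinked} if \(H\ne\pi\) and \(h_Q(F)=|Q|^2\) for every
such \(Q\). Equivalently, for finite \(Q\) all the evaluation maps in
Lemma~\ref{lem:evaluation} are bijections.
\end{definition}

\subsection{Invariance}

We use Stallings' theorem \cite[Theorem~3.4]{Stallings}: a group
homomorphism which is an isomorphism on \(H_1(-;\Z)\) and onto on
\(H_2(-;\Z)\) induces isomorphisms on all quotients by finite terms of the
lower central series. It therefore induces a bijection on homomorphisms to
any nilpotent group.

\begin{theorem}\label{thm:invariance}
Let \(F_0\) and \(F_1\) be stably \(I\)-equivalent surfaces whose subgroups
are proper. Then \(h_Q(F_0)=h_Q(F_1)\) for every finite nilpotent \(Q\).
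\end{theorem}

\begin{proof}
A connected sum with a simply connected manifold changes none of
\(\pi,G,\mu,H\). By \eqref{eq:Gamma} it does not change \(h_Q\). We may
therefore assume that there is an \(I\)-equivalence in \(X\times I\).

Extend it by products to a closed topological embedding
\(\Sigma_g\times\R\to X\times\R\). The preimage in \(M=\wt X\times\R\) is a
covering space of \(\Sigma_g\times\R\), hence is the product of a covering
of \(\Sigma_g\) with \(\R\). Its components correspond bijectively to those
of \(\wt F_0\), and also to those of \(\wt F_1\). Let
\(L\cong L_0\times\R\) be the union of two components. It is closed in
\(M\). Let \(p_i,q_i\) be the corresponding components of \(\wt F_i\).

Put \(U=\wt X\times(-\infty,0)\) and \(V=M\setminus U\). The five-manifold
\(M\) is simply connected, hence orientable. Alexander duality for the
closed pair \((V\cup L,L)\) \cite[Chapter~6, \S9]{Spanier}, followed by
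excision, gives
\[
   H_j(M\setminus L,\,U\setminus L)
   \cong \check H_c^{5-j}(V\cup L,\,L)
   \cong \check H_c^{5-j}(V,\,V\cap L).
\]
Now \(V=\wt X\times[0,\infty)\) and \(V\cap L\cong L_0\times[0,\infty)\).
Both have vanishing compactly supported cohomology. Hence
\(U\setminus L\to M\setminus L\) is a homology equivalence.

The second homology of a connected space surjects onto that of its
fundamental group. So Stallings' theorem applies to
\[
   \Gamma_{p_0q_0}(F_0)=\pi_1(U\setminus L)\longrightarrow\pi_1(M\setminus L).
\]
The same argument with \(U=\wt X\times(1,\infty)\) applies to
\(\Gamma_{p_1q_1}(F_1)\). These two groups thus have equally many
homomorphisms to \(Q\). Take the minimum over \(L\).
\end{proof}

\begin{lemma}\label{lem:unlinked}
The following surfaces are unlinked:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the unknotted sphere in a ball in \(X\), if \(\pi\ne1\);
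\item every \(\pi_1\)-injective surface of positive genus, if \(X\) is
aspherical.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), \(H=1\) and \(G=\pi*\langle\mu\rangle\). The group \(N\) is free on
the elements \(g\mu g^{-1}\), \(g\in\pi\). By \eqref{eq:Gamma}, each
\(\Gamma_{pq}\) is free of rank two.

In (ii), \(H\ne\pi\) because \(H_4(\pi;\Ftwo)=H_4(X;\Ftwo)\ne0\). The space
\(\wt X\) is contractible, and \(p,q\) are properly embedded planes. By the
Thom isomorphism, \(\wt X\setminus(p\cup q)\) has \(H_2=0\) and has
\(H_1=\Z^2\), with a basis of meridians. Apply Stallings' theorem to the map
from the free group on these two meridians to \(\Gamma_{pq}\).
\end{proof}

\section{Tubes and commutator relations}\label{sec:tubes}

We describe two ways to impose a commutator relation on \(G\). The first
raises the genus and keeps the four-manifold. The second keeps the genus
and the homotopy class, and adds a summand \(S^2\times S^2\).

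\subsection{Internal and external tubes}

We recall two standard facts about attaching a tube to a possibly
disconnected oriented surface, compatibly with its orientation, along an
arc whose interior misses the surface \cite{Boyle,BaykurSunukjian}.

\begin{enumerate}[label=\textup{(T\arabic*)}]
\item The isotopy class of the result depends only on the homotopy class of
the arc in the complement, relative to its two end segments. Indeed,
homotopic arcs in a four-manifold are isotopic. The tube around a given arc
is specified by a path of oriented two-planes, with prescribed endpoints,
in the rank-three normal bundle of the arc. This path is unique up to
homotopy because \(\pi_1S^2=1\).
\item The group of the new complement is obtained from the old one by adding
one relation, which identifies the meridians at the two ends of the arc
after transport along the arc. See also
\cite[Sections~3 and~4]{Sunukjian}.
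\end{enumerate}

Orient \(F\), and orient \(X\) near \(z_0\) so that \(\mu\) is a positive
meridian. Choose a small disk \(D\subset F\) about \(z_0\), and a parallel
copy of \(D\) through the basepoint. All arcs will meet \(F\) in
\(D\setminus\{z_0\}\), from the side of this parallel copy.

\begin{definition}\label{def:tubes}
Let \(\lambda\in N\).

The \emph{internal tubing} of \(F\) along \(\lambda\) is the surface in
\(X\) obtained by attaching a tube along an arc from \(D\) to \(D\) which
represents \(\lambda\) when closed up in the parallel disk.

For the \emph{external tubing}, form \(X\#(S^2\times S^2)\) at a fixed small
ball near the basepoint and disjoint from \(F\). Let
\(S_\pm=S^2\times\{t_\pm\}\) be two parallel spheres in the new summand,
with opposite orientations. Fix arcs from the basepoint to \(S_+\) and to
\(S_-\) which run directly into the summand. Tube \(D\) to \(S_+\) along the
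first fixed arc. Tube \(D\) to \(S_-\) along an arc which follows
\(\lambda\) and then the second fixed arc.
\end{definition}

\begin{lemma}\label{lem:tubing}
Let \(F'\) be the internal or external tubing of \(F\) along
\(\lambda\in N\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item The isotopy class of \(F'\) depends only on the element
\(\lambda\in G\).
\item The homotopy class of \(F'\) does not depend on \(\lambda\). The
external tubing is homotopic to \(F\). The internal tubing is null-homotopic
if \(F\) is. In both cases the subgroup \(H\) is unchanged.
\item The complement of \(F'\) has fundamental group
\(G/\ncl{[\mu,\lambda]}\), with meridian \(\mu\) and with the induced map
to \(\pi\).
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is (T1).

For (ii), collapse the tubes onto their core arcs. This shows that the
homotopy class of \(F'\) depends only on the homotopy classes of the arcs in
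the ambient manifold. Since \(\bar\lambda=1\), we may replace \(\lambda\) by
\(1\). The external tubing then changes \(F\) by the element
\([S_+]+[S_-]=0\) of \(\pi_2\). The internal tubing is homotopic to the
composite of \(F\) with the map \(\Sigma_{g+1}\to\Sigma_g\) collapsing the
new handle.

For (iii), note that \(\lambda\) is null-homotopic in \(X\), so it preserves
the local orientation. The relations in (T2) therefore identify positive
meridians. In the internal case the relation is
\(\mu=\lambda\mu\lambda^{-1}\). In the external case,
\((S^2\times S^2)\setminus(S_+\cup S_-)\) is the product of \(S^2\) with an
open annulus. Its fundamental group is infinite cyclic. Because the two
spheres have opposite orientations, one generator \(\nu\) is the positive
meridian of both. So the complement of \(F\cup S_+\cup S_-\) has group
\(G*\langle\nu\rangle\). The two tubes impose \(\mu=\nu\) and
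\(\mu=\lambda\nu\lambda^{-1}\). Eliminating \(\nu\) gives the result.
\end{proof}

Both operations leave a smaller disk about \(z_0\) untouched, so they can be
iterated with the same basepoint and meridian.

\subsection{The effect on the count}

Let \(\Phi\) be the free group on \(x,y\). A \emph{tube word} is an element
\([x,v]\) or \([y,v]\), with a specified \(v\in\Phi\). A tube word becomes
trivial when either letter is set equal to \(1\).

Choose \(\sigma\in G\) with \(s=\bar\sigma\notin H\), and evaluate words of
\(\Phi\) in \(N\) by
\[
   x=\mu,\qquad y=\sigma\mu\sigma^{-1}.
\]
These are meridians of the components \(H\) and \(sH\). By
Lemma~\ref{lem:tubing}, tubing along \(v\) imposes the relation \([x,v]=1\),
and tubing along \(\sigma^{-1}v\sigma\) imposes \([y,v]=1\). We call this
\emph{attaching} the tube word.

\begin{definition}\label{def:admissible}
The element \(\sigma\) is \emph{admissible} if each element of \(\pi\)
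preserving the unordered pair \(\{H,sH\}\) has a lift to \(G\) which, acting
by conjugation, either fixes both \(x\) and \(y\) or exchanges them. It is
\emph{symmetric} if conjugation by some element of \(G\) exchanges \(x\)
and \(y\).
\end{definition}

\begin{proposition}\label{prop:count}
Let \(F\) be unlinked, and let \(F'\) be obtained by attaching tube words
\(\rho_1,\ldots,\rho_k\), internally or externally. Let \(Q\) be a finite
nilpotent group.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose that \(\sigma\) is admissible. Then \(h_Q(F')\) is the number
of pairs \((a,b)\in Q\times Q\) which satisfy all the equations
\(\rho_j(a,b)=1\) and, if \(\sigma\) is symmetric, also all the equations
\(\rho_j(b,a)=1\).
\item Suppose that \(k=1\), that \(\rho_1=[x,y^n]\), and that \(Q\) has
nilpotency class at most two. Then, whether or not \(\sigma\) is admissible,
\(h_Q(F')\) is the number of pairs \((a,b)\) with \([a,b]^n=1\).
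\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:tubing} and \eqref{eq:Gamma}, the group
\(\Gamma_{pq}(F')\) is the quotient of \(\Gamma_{pq}(F)\) by the relators
\begin{equation}\label{eq:translates}
   \rho_j(gxg^{-1},\,gyg^{-1}),\qquad g\in G,\quad 1\le j\le k .
\end{equation}
The two arguments are meridians of the distinct components \(\bar gH\) and
\(\bar gsH\). Unless \(\{\bar gH,\bar gsH\}=\{p,q\}\), one of them is trivial
in \(\Gamma_{pq}(F)\), and then so is the relator.

It follows that a pair outside the \(\pi\)-orbit of \(\{H,sH\}\) still
contributes the largest possible count \(|Q|^2\). The pairs in that orbit
have isomorphic groups, since they differ by deck transformations. So the
minimum is attained at \(\{p,q\}=\{H,sH\}\). For this pair only those \(g\)
matter for which \(\bar g\) preserves \(\{H,sH\}\). Since \(F\) is unlinked,
homomorphisms \(\Gamma_{pq}(F)\to Q\) correspond bijectively to the possible
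images \((a,b)\in Q\times Q\) of \((x,y)\).

In case (i), write such a \(g\) as \(g_1g_0\), where \(g_1\in N\) and
\(g_0\) fixes or exchanges \(x,y\). Then \eqref{eq:translates} is conjugate
in \(N\) to \(\rho_j(x,y)\) or to \(\rho_j(y,x)\). If \(\sigma\) is not
symmetric, only the first kind occurs. If it is symmetric, both kinds occur.

In case (ii), the two arguments in \eqref{eq:translates} are conjugate in
\(N\) to \(x^{\pm1}\) and \(y^{\pm1}\), in some order. In a group of class at
most two, the commutator is bilinear and is unchanged when either argument
is conjugated. Hence each of these relators maps to \([a,b]^{\pm n}\).
\end{proof}

\section{A Turing machine in two meridians}\label{sec:algebra}

\subsection{Inseparability in finite \texorpdfstring{\(2\)}{2}-groups}

The first statement is a variant of the theorems of Slobodskoi and
Kharlampovich \cite{Slobodskoi,Kharlampovich}. We prove the form that we
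need. The proof combines Post's encoding of a Turing machine \cite{Post} with
Steinberg groups. Finite \(2\)-group quotients of a congruence subgroup of a
Steinberg group are used in a similar way in \cite{OpenAI}.

For a unital associative ring \(R\), the group \(\St_4(R)\) has generators
\(e_{ij}(r)\), where \(1\le i\ne j\le4\) and \(r\in R\), and relations
\begin{gather*}
   e_{ij}(r)e_{ij}(r')=e_{ij}(r+r'),\\
   [e_{ij}(r),e_{jl}(r')]=e_{il}(rr')\quad(i\ne l),
   \qquad
   [e_{ij}(r),e_{lm}(r')]=1\quad(j\ne l,\ i\ne m).
\end{gather*}
It maps to \(\GL_4(R)\) by sending the generators to elementary matrices.
Krsti\'c--McCool proved that \(\St_4(R)\) is a finitely presented group
whenever \(R\) is a finitely presented ring
\cite[Theorem~3]{KrsticMcCool}.

\begin{proposition}\label{prop:group}
There are a finitely presented group
\(P=\langle z_1,\ldots,z_d\mid r_1,\ldots,r_\ell\rangle\) and a computable
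sequence of words \(w_n\) in its generators with the following properties.
If \(n\in A\), then \(w_n=1\) in \(P\). If \(n\in B\), then \(w_n\) has
nontrivial image under some homomorphism from \(P\) to a finite \(2\)-group.
\end{proposition}

\begin{proof}
\emph{The rewriting system.}
Take the machine to be deterministic, with one tape, blank symbol \(\Box\),
initial state \(q_0\), and halting states \(q_{\rm acc},q_{\rm rej}\). Let
\(\Omega\) be the finite alphabet consisting of the tape symbols, the states,
and an end marker \(\diamond\). A \emph{configuration} is a word
\(\diamond\,uqv\,\diamond\), where \(q\) is a state and \(u,v\) are possibly
empty words in the tape symbols. The initial configuration on input \(n\) is
\(c_n=\diamond\,q_01^n\diamond\).

For each nonhalting state \(q\), introduce the rule
\(q\,\diamond\to q\,\Box\,\diamond\). Suppose that in state \(q\), reading
\(a\), the machine writes \(a'\) and enters state \(q'\). Introduce
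\[
\begin{array}{ll}
   qa\to a'q'&\text{if it moves right},\\[2pt]
   bqa\to q'ba'\ \text{ and }\ \diamond qa\to\diamond\,q'\,\Box\,a'
   \quad&\text{if it moves left},
\end{array}
\]
where \(b\) ranges over the tape symbols. These finitely many rules
\(l\to r\) simulate the machine and have the following properties.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item A configuration has at most one successor, and has none if its state is
halting.
\item For all words \(u,v\), the word \(ulv\) is a configuration if and only
if \(urv\) is.
\item No rule decreases length.
\end{enumerate}

\medskip
\noindent\emph{The ring.}
Let \(R\) be the quotient of the free associative algebra
\(\Ftwo\langle\Omega\rangle\) by the ideal generated by \(q_{\rm acc}\) and
all the differences \(l-r\). It is a finitely presented ring. Let
\(J\subset R\) be the ideal generated by \(\Omega\). No relation has a
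constant term, so \(R/J=\Ftwo\).

If \(n\in A\), then \(c_n\) equals in \(R\) a word containing
\(q_{\rm acc}\). Hence \(c_n=0\).

Suppose that \(n\in B\). Let \(c\) be the final configuration of the run, and
let \(m\) be its length. Let \(\mathcal C\) be the set of all configurations
whose run reaches \(c\), including \(c\) itself. By (R1) and (R2),
\(ulv\in\mathcal C\) if and only if \(urv\in\mathcal C\). By (R1), no word in
\(\mathcal C\) contains \(q_{\rm acc}\). By (R3), all words in \(\mathcal C\)
have length at most \(m\). Extend the indicator function of \(\mathcal C\)
linearly to \(\Ftwo\langle\Omega\rangle\). These three facts show that it
descends to a linear functional on \(R/J^{m+1}\). Its value on \(c_n\) is
\(1\). Therefore
\begin{equation}\label{eq:survives}
   c_n\notin J^{m+1}.
\end{equation}

\medskip
\noindent\emph{The group.}
Let \(P\) be the kernel of \(\St_4(R)\to\GL_4(R/J)\). It has finite index in a
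finitely presented group, so it is finitely presented. It contains
\(e_{12}(c_n)\). Repeated use of
\(e_{ij}(uv)=[e_{il}(u),e_{lj}(v)]\) expresses this element effectively in
terms of the finitely many elements \(e_{ij}(\omega)\), \(\omega\in\Omega\).
Reidemeister--Schreier rewriting then gives a computable word \(w_n\) for it
in the generators of \(P\).

If \(n\in A\), then \(w_n=e_{12}(0)=1\). If \(n\in B\), map \(P\) to
\(\GL_4(R/J^{m+1})\). The image is a subgroup of the group of matrices
congruent to the identity modulo \(J\). That group has order
\(|J/J^{m+1}|^{16}\), a power of two. By \eqref{eq:survives}, the image of
\(w_n\) is a nontrivial elementary matrix.
\end{proof}

\subsection{Words that vanish under exchange}

The next lemma refines the wreath-product embedding of Neumann--Neumann
\cite{NeumannNeumann}. Property (ii) is what allows deck transformations of
order two.

\begin{lemma}\label{lem:two-letters}
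For every \(d\ge1\) there are words \(u_1,\ldots,u_d\in\Phi\) with the
following property. Given a finite \(2\)-group \(Q_0\) and elements
\(g_1,\ldots,g_d\in Q_0\), there are a finite \(2\)-group \(Q\), a
homomorphism \(\iota:Q_0\to Q\), and elements \(a,b\in Q\) such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(u_i(a,b)=\iota(g_i)\) for all \(i\);
\item \(u_i(b,a)=1\) for all \(i\);
\item \([b,[b,\iota(g)]]\ne1\) for every \(g\ne1\) in \(Q_0\).
\end{enumerate}
\end{lemma}

\begin{proof}
Put \(W(\alpha,\beta,\gamma)=[\beta\gamma,\alpha\beta]\). This word is
trivial whenever its three arguments commute. For \(-1\le j\le d\), let
\(m_j=2^{j+2}\) and \(x_j=y^{m_j}xy^{-m_j}\). Define
\[
   u_i=W(x_{-1},x_0,x_i),\qquad 1\le i\le d .
\]

\medskip
\noindent\emph{Writing the \(g_i\) in involutions.}
Let \(e\ge4\) be a power of two divisible by the exponent of \(Q_0\). Let
\(\Delta\) be the dihedral group of maps \(t\mapsto\pm t+c\) of \(\Z/e\), and
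form the finite \(2\)-group
\[
   Q_1=Q_0^{\,\Z/e}\rtimes\Delta,
   \qquad
   (\delta f\delta^{-1})(t)=f(\delta^{-1}t).
\]
For \(g\in Q_0\), let \(\hat g\in Q_1\) be the constant function with value
\(g\). Define \(\alpha,\beta\in\Delta\) and \(f_i\in Q_0^{\,\Z/e}\) by
\[
   \alpha(t)=1-t,\qquad \beta(t)=-t,\qquad f_i(t)=g_i^{\,t},
\]
and put \(\gamma_i=\beta f_i\). Since \(\beta f_i\beta=f_i^{-1}\), we have
\(\alpha^2=\beta^2=\gamma_i^2=1\). The element \(\alpha\beta\) is translation
by one, and \(\beta\gamma_i=f_i\). So \([f_i,\alpha\beta]\) is the function
\(t\mapsto g_i^{\,t}g_i^{-(t-1)}\). That is,
\begin{equation}\label{eq:W}
   W(\alpha,\beta,\gamma_i)=\hat g_i .
\end{equation}

\medskip
\noindent\emph{Storing the involutions in one element.}
Let \(M=2^{d+4}\), and form the finite \(2\)-group
\[
   Q=Q_1^{\,\Z/M}\rtimes\langle b\mid b^M\rangle,
   \qquad
   (b\psi b^{-1})(t)=\psi(t+1).
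\]
Let \(\iota(g)\) be the function with value \(\hat g\) at \(0\) and value
\(1\) elsewhere. Let \(a\) be the function with
\[
   a(m_{-1})=\alpha,\qquad a(m_0)=\beta,\qquad
   a(m_i)=\gamma_i\quad(1\le i\le d),
\]
and with value \(1\) elsewhere. Then \(a^2=1\), and \(u_i(a,b)\) is the
function
\[
   t\longmapsto W\bigl(a(t+m_{-1}),\,a(t+m_0),\,a(t+m_i)\bigr).
\]
By \eqref{eq:W}, its value at \(0\) is \(\hat g_i\).

The differences \(m_{j'}-m_j\), for ordered pairs \(j\ne j'\), are distinct
integers, since the \(m_j\) are distinct powers of two. They have absolute
value less than \(M/4\), so they remain distinct modulo \(M\). Hence, for
\(t\ne0\), at most one of the numbers \(t+m_j\) lies in the support of \(a\).
At most one argument of \(W\) is then nontrivial, and its value is \(1\).
This proves (i).

Every \(m_j\) is even and \(a^2=1\). Under the substitution \(x=b\), \(y=a\),
each \(x_j\) therefore becomes \(b\). So \(u_i(b,a)=W(b,b,b)=1\), which is
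(ii).

Finally, \([b,\psi](t)=\psi(t+1)\psi(t)^{-1}\). Applying this twice shows
that \([b,[b,\iota(g)]]\) has value \(\hat g\) at \(t=-2\). This proves
(iii).
\end{proof}

\begin{proposition}\label{prop:words}
There are tube words \(\rho_1,\ldots,\rho_{2\ell}\) and a computable sequence
\(v_n\in\Phi\) such that the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If \(n\in A\), then \(v_n\) lies in the normal closure of the
\(\rho_j\).
\item If \(n\in B\), then some finite \(2\)-group contains elements \(a,b\)
with
\[
   \rho_j(a,b)=\rho_j(b,a)=1\quad\text{for all }j,
   \qquad
   [b,v_n(a,b)]\ne1 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Take \(P\) and \(w_n\) from Proposition~\ref{prop:group}, and
\(u_1,\ldots,u_d\) from Lemma~\ref{lem:two-letters}. Put
\[
   R_j=r_j(u_1,\ldots,u_d),\qquad
   W_n=w_n(u_1,\ldots,u_d),\qquad
   v_n=[y,W_n].
\]
Let the tube words be \([x,R_j]\) and \([y,R_j]\), for \(1\le j\le\ell\).

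Modulo these words, every \(R_j\) is central in \(\Phi\). If \(n\in A\), then
\(W_n\) is a product of conjugates of the \(R_j^{\pm1}\). So \(W_n\) is also
central in the quotient, and \(v_n\) is trivial there.

If \(n\in B\), choose \(\phi:P\to Q_0\), with \(Q_0\) a finite \(2\)-group and
\(\phi(w_n)\ne1\). Apply Lemma~\ref{lem:two-letters} to \(g_i=\phi(z_i)\).
Then \(R_j(a,b)=\iota\phi(r_j)=1\) and \(R_j(b,a)=r_j(1,\ldots,1)=1\).
Moreover,
\[
   [b,v_n(a,b)]=[b,[b,\iota\phi(w_n)]]\ne1 .\qedhere
\]
\end{proof}

From now on, put \(k_0=2\ell+1\). This number does not depend on any
four-manifold.

\section{Applications}\label{sec:applications}

We first combine the preceding sections into a criterion for inseparable
families. We then verify it for the unknotted sphere and for
\(\pi_1\)-injective surfaces, and finish with the characterization of simply
connected four-manifolds.

\subsection{A general criterion}

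\begin{convention}\label{conv:input}
For algorithmic statements, fix a smooth triangulation of the ambient
manifold. A surface is specified, up to isotopy, by a locally flat
subcomplex of a subdivision. The choice of format is not important. The
members of each family below differ only in the path of one tube, and that
path is spelled by a computable word in finitely many fixed loops.
\end{convention}

\begin{theorem}\label{thm:criterion}
Let \(F\subset X\) be an unlinked surface of genus \(g\) with an admissible
element \(\sigma\), and let \(k\ge k_0\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item The manifold \(X\) contains an inseparable family of genus \(g+k\). Its
members are null-homotopic if \(F\) is.
\item The manifold \(X\#k(S^2\times S^2)\) contains an inseparable family of
surfaces homotopic to \(F\).
\end{enumerate}
\end{theorem}

\begin{proof}
Use internal tubings for (i) and external tubings for (ii). Attach to \(F\)
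the \(2\ell\) words of Proposition~\ref{prop:words}, followed by \(k-k_0\)
copies of \([x,1]\). Call the result \(F^-\). Let \(F_n\) be obtained from
\(F^-\) by attaching \([y,v_n]\), and let \(F_*\) be obtained from \(F^-\) by
attaching \([y,1]\). In the external case the last connected sum is made at
one fixed ball, so all these surfaces lie in the same manifold. Their genera
and homotopy classes are as stated, by Lemma~\ref{lem:tubing}(ii).

The family is computable. Fix piecewise-linear loops for \(\mu\) and
\(\sigma\) in the complement of \(F^-\). Given \(n\), concatenate them
according to the word \(\sigma^{-1}v_n\sigma\), put the resulting arc in
general position, and attach a thin tube along it.

Suppose that \(n\in A\). The relations \(\rho_j=1\) hold in the group of the
complement of \(F^-\). By Proposition~\ref{prop:words}(i),
\(\sigma^{-1}v_n\sigma=1\) in that group. By Lemma~\ref{lem:tubing}(i),
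applied to \(F^-\), the surface \(F_n\) is smoothly isotopic to \(F_*\).

Suppose that \(n\in B\). Take the finite \(2\)-group \(Q\) and the pair
\((a,b)\) of Proposition~\ref{prop:words}(ii). By
Proposition~\ref{prop:count}(i), the numbers \(h_Q(F_*)\) and \(h_Q(F_n)\)
count the solutions in \(Q\times Q\) of two systems of equations, and the
second system contains every nontrivial equation of the first. The pair
\((a,b)\) solves the first system, whether or not \(\sigma\) is symmetric. It
fails the equation \([y,v_n]=1\) of the second. Hence
\[
   h_Q(F_n)<h_Q(F_*).
\]
By Theorem~\ref{thm:invariance}, \(F_n\) and \(F_*\) are not stably
\(I\)-equivalent.
\end{proof}

\subsection{Null-homotopic surfaces and two-spheres}

\begin{proof}[Proof of the Main Theorem, parts \textup{(i)} and \textup{(ii)}]
Let \(F\) be the unknotted sphere in a ball in \(X\). It is unlinked by
Lemma~\ref{lem:unlinked}. We have \(H=1\) and \(G=\pi*\langle\mu\rangle\).
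Let \(\sigma=s\) be any nontrivial element of the free factor \(\pi\).

If \(s^2\ne1\), only the identity of \(\pi\) preserves \(\{1,s\}\). If
\(s^2=1\), the stabilizer is \(\{1,s\}\), and conjugation by \(s\) exchanges
\(x=\mu\) and \(y=s\mu s^{-1}\). In both cases \(\sigma\) is admissible. Apply
Theorem~\ref{thm:criterion}.
\end{proof}

\subsection{\texorpdfstring{\(\pi_1\)}{pi1}-injective surfaces}

\begin{proof}[Proof of the Main Theorem, part \textup{(iii)}]
The surface \(F\) is unlinked by Lemma~\ref{lem:unlinked}, and a surface
homotopic to it is again \(\pi_1\)-injective. By
Theorem~\ref{thm:criterion}(ii), it suffices to find an admissible element.

Suppose that \(H\cap sHs^{-1}=1\). Then \(s\notin H\). The stabilizer of
\(\{H,sH\}\) contains \(H\cap sHs^{-1}\) with index at most two. Since \(X\)
is aspherical, \(\pi\) is torsion-free, so this stabilizer is trivial. Every
lift \(\sigma\) of \(s\) is admissible.

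Suppose instead that \(F\) is a fiber of a bundle \(X\to S\). Then
\(X\setminus F\) fibers over the punctured surface. The group \(K\) of a
nearby fiber is normal in \(G\) and maps isomorphically onto \(H\). The normal
subgroups \(K\) and \(N\) thus intersect trivially, so they commute. Choose any
\(\sigma\) with \(s=\bar\sigma\notin H\). Since \(\pi/H=\pi_1S\) is
torsion-free, no element of \(\pi\) exchanges \(H\) and \(sH\). The stabilizer
of the pair is therefore \(H\). Its elements lift to \(K\), and these lifts fix
\(x\) and \(y\).
\end{proof}

\begin{proposition}\label{prop:examples}
An element \(s\) with \(H\cap sHs^{-1}=1\) exists in the following cases:
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(F\) is a totally geodesic surface in a closed hyperbolic
four-manifold;
\item \(F\) is the base surface \(\Sigma\subset N_g^K\subset Y_\tau\) of
\cite{Niu}.
\end{enumerate}
\end{proposition}

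\begin{proof}
In (i), the limit set \(\Lambda\) of \(H\) is a circle in \(S^3\). The pairs of
fixed points of loxodromic elements of \(\pi\) are dense in \(S^3\times S^3\),
so some such element has both fixed points outside \(\Lambda\). A large power
\(s\) of it satisfies \(s\Lambda\cap\Lambda=\varnothing\). A nontrivial element
of \(H\cap sHs^{-1}\) would have its fixed points in this intersection.

For (ii), recall from \cite{Niu} that \(N_g^K\) is a \(\pi_1\)-injective graph
manifold in \(Y_\tau\). It is the union of two Seifert pieces
\(W_R=R\times S^1\) and \(W_K\) along two tori. Both base orbifolds are
orientable and hyperbolic, and the fibers do not match across either torus.
The surface is the union of \(R\times\{\mathrm{pt}\}\) and an annulus in
\(W_K\) joining the two tori.

Let \(T\) be the Bass--Serre tree of this splitting. The tree of the induced
splitting of \(H\) maps to \(T\) locally injectively. At an \(R\)-vertex this
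follows from the product structure of \(W_R\). At an annulus vertex it holds
because the two edges correspond to different tori. The image is an
\(H\)-invariant subtree \(T_H\). At each of its \(W_K\)-vertices, \(T_H\)
contains exactly one edge from each of the two orbits of edges under the
vertex stabilizer, and both orbits are infinite.

Choose such a vertex \(v\), and a geodesic of length four from \(v\) to a
vertex \(v'\), with first edge outside \(T_H\). Choose \(s\) with \(sv=v'\).
After multiplying \(s\) on the left by an element fixing \(v'\), we may assume
that the last edge lies outside \(sT_H\). The geodesic is then the unique
shortest path from \(T_H\) to \(sT_H\), so \(H\cap sHs^{-1}\) fixes it
pointwise. An element fixing two edges at a vertex lies in the regular fiber
subgroup of that vertex, because distinct peripheral subgroups of the base
orbifold group intersect trivially. The fiber subgroups of adjacent vertices
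also intersect trivially. Hence \(H\cap sHs^{-1}=1\).
\end{proof}

\subsection{The simply connected dichotomy}

\begin{corollary}\label{cor:infinite}
If \(\pi_1X\ne1\), then \(X\) contains infinitely many null-homotopic tori, no
two of which are stably \(I\)-equivalent. If \(X\) is aspherical and
\(F\subset X\) is any \(\pi_1\)-injective surface of positive genus, then
\(X\#(S^2\times S^2)\) contains infinitely many surfaces homotopic to \(F\),
no two of which are stably \(I\)-equivalent.
\end{corollary}

\begin{proof}
Start from the unknotted sphere or from \(F\), respectively. Both are unlinked
by Lemma~\ref{lem:unlinked}. Choose any \(\sigma\) with
\(\bar\sigma\notin H\). For \(n\ge1\), let \(E_n\) be obtained by attaching
\([x,y^n]\), internally in the first case and externally in the second.

Let \(1\le m<n\), and let \(Q\) be the Heisenberg group over \(\Z/n\). Its
commutator subgroup is cyclic of order \(n\) and is generated by a single
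commutator. Proposition~\ref{prop:count}(ii) gives
\(h_Q(E_m)<|Q|^2=h_Q(E_n)\). Apply Theorem~\ref{thm:invariance}.
\end{proof}

\begin{proof}[Proof of the Main Theorem, equivalence of
\textup{(a)}--\textup{(d)}]
If \(X\) is simply connected, two surfaces are concordant if and only if they
have the same genus and, for some choice of orientations, the same integral
homology class. This is Sunukjian's theorem
\cite[Theorem~6.1]{Sunukjian}; see also \cite[Corollary~B]{Hellsten}. The
condition holds for homotopic surfaces, and it can be checked from a
triangulation for any two surfaces. So (a) implies (b), (c) and (d).

If \(X\) is not simply connected, the tori of Corollary~\ref{cor:infinite}
show that (b) and (c) fail. An algorithm as in (d), applied to the family in
part (i), would decide the set of \(n\) for which \(F_n\) is concordant to
\(F_*\). This set contains \(A\) and misses \(B\). So (d) fails as well.
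\end{proof}

\section{Questions and further directions}\label{sec:questions}

Our method leaves the following points open.

\begin{question}
What is the least genus in which concordance becomes undecidable? Is it
decidable for tori in \(S^1\times S^3\)?
\end{question}

We have not estimated \(k_0\), and the value produced by our proof is very
large. Infinitely many concordance classes appear in genus one, whereas our
encoding uses two tubes for each relator of \(P\).

\begin{question}
Is concordance undecidable for \(\pi_1\)-injective surfaces in the four-torus,
or in a product of two surfaces, without stabilization?
\end{question}

By Lemma~\ref{lem:unlinked}, the counts \(h_Q\) do not distinguish
\(\pi_1\)-injective surfaces in an aspherical manifold. A proof would need
other information, such as the action of \(H\cap sHs^{-1}\) on the nilpotent
quotients of \(\Gamma_{pq}\).

\begin{question}
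Which homotopy classes have an undecidable concordance problem after
stabilization?
\end{question}

A dual sphere makes every \(\Gamma_{pq}\) trivial, and a
\(\pi_1\)-surjective surface has only one lift. Unlinked surfaces are at the
opposite extreme. It would be interesting to locate the boundary between
these cases in terms of the equivariant intersection numbers of the surface
with \(\pi_2X\).

\end{document}
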